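\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title{The Six-Functor-Formalisms Extending Coherent Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{SATZ}{Theorem}[section]
\newtheorem{HAUPTSATZ}[SATZ]{Main theorem}
\newtheorem{LEMMA}[SATZ]{Lemma}
\newtheorem{DEF}[SATZ]{Definition}
\newtheorem{PROP}[SATZ]{Proposition}
\newtheorem{KOR}[SATZ]{Corollary}
\theoremstyle{definition}
\newtheorem{BEISPIEL}[SATZ]{Example}
\newtheorem{BEM}[SATZ]{Remark}
\newtheoremstyle{bare}{}{}{\normalfont}{}{\bfseries}{}{.5em}{\thmnumber{#2}.}
\theoremstyle{bare}
\newtheorem{PAR}[SATZ]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
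\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bd}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\maketitle

{\footnotesize {\em Keywords:} six-functor-formalisms, Grothendieck duality, solid modules, idempotent algebras, algebraic power series}

\section*{Abstract}

We classify the six-functor-formalisms on schemes which extend quasi-coherent sheaves and their proper push-forwards. Each of them is determined by its category over the base ring and by one idempotent algebra, subject to a short list of explicit conditions. There is an initial such formalism. Among the algebraic ones, the solid formalism of Clausen and Scholze is final, and it is the only one in which cohomology with compact support is reflexive. In positive characteristic we compute the initial formalism: it is obtained from the solid one by replacing formal power series by algebraic ones. Over $\Z$ there is a continuum of formalisms between the initial and the final one.

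\tableofcontents

\section*{Introduction}

\subsection*{Coherent duality and the six functors}

Let $k$ be a noetherian ring and let $\mathcal{S}$ be the category of separated (derived) schemes of finite type over $k$. A six-functor-formalism on $\mathcal{S}$ provides categories $\DD(X)$ and adjoint pairs
\[ f^* \dashv f_*, \qquad f_! \dashv f^!, \qquad \otimes \dashv \mathcal{HOM}, \]
whose compatibilities are governed by the correspondences in $\mathcal{S}$. This was made precise by H\"ormann \cite{Hor16} for ordinary categories, and by Liu--Zheng \cite{LZ12} and Mann \cite{Man22} for $\infty$-categories.

Quasi-coherent sheaves form what is called a Grothendieck context in \cite{Hor16}: one can put $f_!=f_*$ for all $f$. But then $f^!$ is the functor of Grothendieck duality only for proper $f$. The latter is not local unless $j^!=j^*$ for open immersions, and this requires an extension by zero $j_!$ which does not exist on quasi-coherent sheaves. Hence the categories have to be enlarged. Deligne \cite{Del66} used pro-objects, and Clausen and Scholze \cite{Sch19} obtained all six functors using solid modules; see \cite{Ren25} for a comparison. In this article we determine {\em all} possible enlargements, and the place of solid modules among them.

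\vspace{0.2cm}

{\bf Definition \ref{DEFCOH}.} {\em A coherent six-functor-formalism is a stable presentable six-functor-formalism $\DD$ on $\mathcal{S}$ with Zariski descent, in which $f_!=f_*$ for proper morphisms and $j^!=j^*$ for open immersions, together with functors $\iota:\QCoh(X)\to\DD(X)$ compatible with $\otimes$, with $f^*$, and with $f_*$ for proper $f$.}

\subsection*{The classification}

Let $j:\Af^1\to\PP^1$ be the inclusion and let $t$ be the coordinate at infinity. In a coherent six-functor-formalism the cone of $j_!\one\to\one$ is an idempotent $k[t]$-algebra $A$ in $\CC=\DD(\Spec k)$. It should be thought of as the algebra of germs of functions at $t=0$. It satisfies $A/t=\one$, and therefore carries an operator $S:a\mapsto (a-a(0))/t$. We call an idempotent $k[t]$-algebra with $A/t=\one$ a {\em germ algebra} if the endomorphisms
\[ 1-ct \quad (c\in k), \qquad 1-t_1t_2, \qquad 1-(S_1+S_2)t_3, \qquad 1-S_1S_2t_3 \]
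of $A$, $A^{\otimes 2}$, $A^{\otimes 3}$, and $A^{\otimes 3}$, respectively, are invertible.

\vspace{0.2cm}

{\bf Main theorem \ref{MAINCLASS}.} {\em The association $\DD\mapsto(\CC,A)$ is an equivalence between coherent six-functor-formalisms and $k$-linear tensor categories equipped with a germ algebra.}

\vspace{0.2cm}

The K\"unneth formula, Poincar\'e duality and \'etale descent hold automatically (Corollary~\ref{KORAUTO}).

The passage from a germ algebra to a formalism is a variant of the abstract GAGA theorem of Clausen and Scholze \cite[Lectures VI, VII]{CS26}. The idea of treating an idempotent algebra at infinity as the locus where a function is unbounded, and of extracting valuations from it, is theirs. The principle that a six-functor-formalism should be governed by its affine line is explained in \cite{Sch25}. What is added here is the converse, and the fact that the resulting moduli problem is simple enough to have an initial and a final solution which can be described.

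\subsection*{The final and the initial formalism}

We call $\DD$ {\em algebraic} if the unit objects are compact, if $\iota$ is fully faithful, and if $\CC$ is generated by the cohomology with compact support of quasi-coherent sheaves. The first two conditions exclude, for instance, the formalisms of analytic geometry, in which the affine line has more functions than polynomials. The last one says that nothing unnecessary has been added. The formalism $\DD_\blacksquare$ of light solid modules is algebraic, with germ algebra $k[[t]]$.

\vspace{0.2cm}

{\bf Main theorem \ref{MAINFINAL}.} {\em The solid formalism $\DD_\blacksquare$ is the final algebraic coherent six-functor-formalism. It is the only one in which the objects $R\Gamma_c(\Af^n,\OO)$ are reflexive.}

\vspace{0.2cm}

Thus solid modules are forced by the six functors and biduality; no topology or condensed structure enters the characterization. Without biduality there are many other solutions. In any algebraic formalism $R\Gamma_c(\Af^n,\OO)$ is a shift of $A^{\otimes n}$, and a morphism $A^{\otimes n}\to A^{\otimes m}$ has a {\em kernel} in $k[x_1,\dots,x_n][[t_1,\dots,t_m]]$. In $\DD_\blacksquare$ all kernels occur. Every class of kernels which contains the rational functions and is closed under sums, composition and tensor product defines a formalism (Proposition~\ref{PROPCALC}).

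\vspace{0.2cm}

{\bf Main theorem \ref{MAININITIAL}.} {\em There is an initial coherent six-functor-formalism. It is algebraic, and its kernels are those generated by the rational functions. If $k$ has positive characteristic, then in the initial formalism
\[ \Hom(A^{\otimes n},A^{\otimes m}) = k[x_1,\dots,x_n,t_1,\dots,t_m]^h, \]
the henselization along $(t_1,\dots,t_m)$, concentrated in degree zero.}

\vspace{0.2cm}

This is the coherent counterpart of the theorem of Drew and Gallauer \cite{DG22} that stable motivic homotopy theory is the initial formalism of constructible type. For locally compact spaces see \cite{Zhu25, BV26}. In contrast to the motivic case, in positive characteristic the universal object is completely explicit. The reason is that $\OO$ is then a torsion sheaf, so that \'etale proper base change applies to it. The same dichotomy is known for GAGA on henselian schemes, which holds in positive characteristic by work of Devadas and fails in characteristic zero by an example of de Jong, cf.\@ \cite{Dev23}. The theorem of Furstenberg \cite{Fur67} and Deligne \cite{Del84} on diagonals of algebraic power series becomes the statement that morphisms can be composed. In characteristic zero we determine the kernels of the initial formalism, but we do not know whether morphisms are determined by their kernels (Remark~\ref{BEMOPEN}).

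\subsection*{Overview}

Section~\ref{SECDEF} contains the definitions, and Section~\ref{SECOPEN} collects facts on idempotents. In Section~\ref{SECGERM} a formalism is associated with a germ algebra, and in Section~\ref{SECCLASS} it is shown that all formalisms arise in this way. Section~\ref{SECSOLID} treats kernels and the universal property of solid modules. In Section~\ref{SECINITIAL} the initial formalism is constructed and is computed by comparison with a category of \'etale sheaves.

\section{Coherent six-functor-formalisms}\label{SECDEF}

\begin{PAR}
Categories are $\infty$-categories, and $\Mod_k$ is the derived category of $k$. A {\bf tensor category} is a commutative $\Mod_k$-algebra in presentable categories. A {\bf tensor functor} is a morphism of such, so it is $k$-linear, symmetric monoidal, and preserves colimits. We write $\Hom(M,N)\in\Mod_k$ for the mapping complex and $N/M$ for the cone of a morphism $M\to N$.
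\end{PAR}

\begin{PAR}
Base change for quasi-coherent sheaves requires derived fiber products. Let therefore $\mathcal{S}$ be the category of derived $k$-schemes $X$ whose underlying scheme $X_0$ is separated and of finite type, and whose sheaves $\pi_i\OO_X$ are countably generated. The last condition only serves to make $\mathcal{S}$ small. A morphism is proper, resp.\@ a closed immersion, if this holds for the underlying schemes.

Every $f:X\to Y$ is the composition of an open immersion and a proper morphism. Indeed, by Nagata's theorem and after blowing up the boundary there is an {\em affine} open immersion $j:X_0\to\overline{X}_0$ with $\overline{X}_0$ proper over $Y_0$. Then equip $\overline{X}_0$ with the structure sheaf $j_*\OO_X\times_{j_*\OO_{X_0}}\OO_{\overline{X}_0}$.

We use the following facts \cite{BFN10}. The category $\QCoh(X)$ is compactly generated by the perfect complexes. For any $f:X\to Y$ the functor $f_*$ preserves colimits and is $\QCoh(Y)$-linear. Finally, $\QCoh(X\times_YZ)=\QCoh(X)\otimes_{\QCoh(Y)}\QCoh(Z)$.
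\end{PAR}

\begin{DEF}\label{DEFCOH}
A {\bf coherent six-functor-formalism} is a functor $\DD$ from $\mathcal{S}^{\op}$ to tensor categories, together with a natural transformation $\iota:\QCoh\to\DD$, such that:
\begin{itemize}
\item[(C1)] For every open immersion $j$, the functor $j^*$ has a left adjoint $j_!$ which satisfies base change and the projection formula.
\item[(C2)] For every proper morphism $f$, the right adjoint $f_*$ of $f^*$ preserves colimits, satisfies base change and the projection formula, and commutes with $\iota$.
\item[(C3)] $\DD$ is a sheaf for the Zariski topology.
\end{itemize}
A morphism is a natural transformation under $\QCoh$ which commutes with the functors $j_!$ and $f_*$ in (C1) and (C2).
\end{DEF}

All of these conditions ask that canonical exchange morphisms be invertible. We often omit $\iota$ from the notation.

\begin{PAR}\label{PARCORR}
Base change of $j$ along itself shows that $j_!$ is fully faithful, and the projection formula gives $j_!j^*=j_!\one\otimes-$. If $j',f'$ are the base changes of $j$ and of a proper $f$ along each other, then
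\[ f_*j'_!j'^*M=f_*(f^*j_!\one\otimes M)=j_!\one\otimes f_*M=j_!f'_*j'^*M. \]
Hence the construction theorem of Liu--Zheng and Mann applies (\cite[Proposition~A.5.10]{Man22}, \cite[Theorems~A and~B]{CLL25}): $\DD$ extends canonically to a lax symmetric monoidal functor on the correspondences in $\mathcal{S}$, with $f_!=\overline{f}_*j_!$ for any compactification $f=\overline{f}j$. The right adjoints exist by presentability. So $\DD$ is a six-functor-formalism in the usual sense.
\end{PAR}

\section{Opens in a tensor category}\label{SECOPEN}

The material in \ref{PAROPEN} and \ref{PARPOINTS} is standard, cf.\@ \cite{BF11} and \cite[Lecture~V]{CS26}.

\begin{PAR}\label{PAROPEN}
An {\bf open} of a tensor category $\MM$ is a morphism $e\to\one$ such that $e\otimes e\to e$ is invertible. Equivalently, $\one/e$ is an idempotent algebra. The opens form a distributive lattice, with $e\le e'$ if and only if $e\otimes\one/e'=0$, and with
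\[ e\wedge e'=e\otimes e', \qquad \one/(e\vee e')=\one/e\otimes\one/e'. \]
Let $\MM\to\MM_e$ be the universal tensor functor annihilating $\one/e$. Its kernel consists of the $M$ with $e\otimes M=0$ and determines $e$. It has a fully faithful $\MM$-linear left adjoint with image $e\otimes\MM$. For a tensor functor $G:\MM\to\mathcal{N}$ we have $\MM_e\otimes_\MM\mathcal{N}=\mathcal{N}_{G(e)}$. Furthermore
\begin{equation}\label{eqglue}
\MM_{e\vee e'}=\MM_e\times_{\MM_{e\wedge e'}}\MM_{e'}.
\end{equation}
By \ref{PARCORR}, axiom (C1) says that $\DD(U)=\DD(X)_{j_!\one}$ for an open $j_!\one$ whose formation commutes with pull-back.
\end{PAR}

\begin{PAR}\label{PARPOINTS}
A {\bf point} of $\MM$ is a prime thick tensor ideal $\mathfrak{P}$ of $\MM$, regarded as a small category in a larger universe. We say that $\mathfrak{P}$ {\bf lies in} an object $M$ if $M\notin\mathfrak{P}$. Points pull back along tensor functors. An object in which no point lies is $\otimes$-nilpotent \cite[Corollary~2.4]{Bal05}. Hence {\em a tensor product of opens and idempotent algebras vanishes if no point lies in it}.

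Each point lies in exactly one of $e$ and $\one/e$. It follows that an open is determined by its set of points, and that $\wedge$ and $\vee$ correspond to intersection and union. We call a set of points open if it comes from an open.
\end{PAR}

\begin{PAR}\label{PARQ}
Fix a tensor category $\CC$ and put
\[ \QQ(X):=\QCoh(X)\otimes_{\Mod_k}\CC. \]
This is a Zariski sheaf. For an open subscheme $j:W\to X$ the object $\OO_W:=j_*\one$ is an idempotent algebra in $\QQ(X)$ with category of modules $\QQ(W)$. The points of $\QQ(W)$ are the points of $\QQ(X)$ lying in $\OO_W$. For a given point $\mathfrak{P}$, the $W$ with this property form a prime filter. So there is a unique $z\in X$ such that $\mathfrak{P}$ lies in $\OO_W$ if and only if $z\in W$. We say that $\mathfrak{P}$ lies {\bf over} $z$. By \ref{PARPOINTS}, an open is an $\OO_W$-module if and only if all its points lie over $W$.
\end{PAR}

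\begin{LEMMA}\label{LEMMAOPEN}
\begin{enumerate}
\item A set of points of $\QQ(X)$ is open if it is open in $\QQ(W_i)$ for the members $W_i$ of a Zariski cover.
\item Let $e$ be an open of $\QQ(X)$ whose points lie over $W$, and let $e'$ be an open of $\QQ(W)$. Then the intersection of $e$ and $e'$ is open in $\QQ(X)$.
\end{enumerate}
\end{LEMMA}
\begin{proof}
1.\@ On the overlaps the given opens have the same points. Hence they agree, and they glue because $\QQ$ is a sheaf.

2.\@ The required open is $e\otimes j_*e'\to e\otimes\OO_W\cong e\to\one$.
\end{proof}

\section{The formalism associated with a germ algebra}\label{SECGERM}

We keep the notation of \ref{PARQ}. Powers $A^{\otimes n}$ are always formed in $\CC$, and a subscript $i$ indicates that an operator acts on the $i$-th factor.

\begin{DEF}\label{DEFGERM}
A {\bf germ algebra} in $\CC$ is an idempotent algebra $A$ in the category of $k[t]$-modules in $\CC$ with the following two properties.
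\begin{itemize}
\item[(G1)] The unit induces an isomorphism $\one\to A/t$. Equivalently, $(\mathrm{unit},t):\one\oplus A\to A$ is invertible. We denote the components of the inverse by $\ev:A\to\one$ and $S:A\to A$.
\item[(G2)] The endomorphisms $1-ct$ of $A$ for $c\in k$, the endomorphism $1-t_1t_2$ of $A^{\otimes2}$, and the endomorphisms $1-(S_1+S_2)t_3$ and $1-S_1S_2t_3$ of $A^{\otimes3}$ are invertible.
\end{itemize}
A morphism $(\CC,A)\to(\CC',A')$ is a tensor functor $G$ such that $G(A)\cong A'$ as $k[t]$-algebras.
\end{DEF}

Since idempotent algebras form a poset, $G(A)\cong A'$ is a condition on $G$ and not an additional datum.

\begin{PAR}\label{PARB}
Assume for the moment only (G1). Cover $\PP^1$ by $\Af^1=\Spec k[x]$ and $\Spec k[t]$, where $t=1/x$. The push-forward of $A$ from the second chart is an idempotent algebra in $\QQ(\PP^1)$. Write it as $\one/b$ for an open $b$. By (G1) we have $b/t=0$ on the second chart, so $b$ is an $\OO_{\Af^1}$-module.

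For a function $f$ on $X$ let $\bd{f}$ be the pull-back of $b$ along $x=f$, and let $[f]$ be its pull-back along $t=f$. These are opens of $\QQ(X)$. One should read them as ``$f$ is bounded'' and ``$f$ has a bounded inverse''. The points of $[f]$ lie over $\{f\ne0\}$, and there we have $[f]=\bd{1/f}$. Since $\one/b$ restricts to $A[1/t]=A[x]/(1-xt)$ on $\Af^1$, we have
\begin{equation}\label{equnbounded}
\one/\bd{f}=(\OO_X\otimes A)/(1-ft).
\end{equation}
\end{PAR}

\begin{LEMMA}\label{LEMMAG2}
Assume (G1).
\begin{enumerate}
\item The $k[x]$-module $b|_{\Af^1}[1]=A[1/t]/k[x]$ is identified with $A$ by $a\mapsto ta$, and $x$ acts as $S$.
\item Property (G2) is equivalent to the relations
\[ \bd{c}=\one \text{ on } \Spec k, \qquad \bd{x}\vee\bd{1/x}=\one \text{ on } \mathbb{G}_m, \]
\[ \bd{x_1}\wedge\bd{x_2}\le\bd{x_1+x_2}\wedge\bd{x_1x_2} \text{ on } \Af^2. \]
\end{enumerate}
\end{LEMMA}
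\begin{proof}
1.\@ Iterating the decomposition $A=\one\oplus tA$ gives $A[1/t]=k[x]\oplus tA$. On the quotient by $k[x]$ we have $x\circ\mathrm{unit}=0$ and $x\circ t=\id$. These two equations characterize $S$.

2.\@ By (\ref{equnbounded}) we have $\one/\bd{c}=A/(1-ct)$, and the object $\one/\bd{x}\otimes\one/\bd{1/x}$ is
\[ A^{\otimes2}[x^{\pm1}]/(1-xt_1,\,1-x^{-1}t_2)=A^{\otimes2}/(1-t_1t_2). \]
For $g\in k[x_1,x_2]$, by 1.\@, the object of $\CC$ underlying $\bd{x_1}\otimes\bd{x_2}\otimes\one/\bd{g}$ is a shift of the cone of $1-g(S_1,S_2)t_3$ on $A^{\otimes3}$. The relations state that these objects vanish.
\end{proof}

\begin{PAR}\label{PARVAL}
Now let $A$ be a germ algebra and let $\mathfrak{P}$ be a point of $\QQ(X)$ over $z$. Consider the germs $f\in\OO_{X_0,z}$ such that $\mathfrak{P}$ lies in $\bd{f}$, where $f$ is represented on an affine neighborhood of $z$. By Lemma~\ref{LEMMAG2} they form a $k$-subalgebra which contains $f$ or $1/f$ for every unit $f$. It contains the maximal ideal because $f$ acts invertibly on (\ref{equnbounded}). Hence it is the preimage of a valuation ring
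\[ V_\mathfrak{P}\subseteq k(z). \]
For $g:X\to Y$, the image of $\mathfrak{P}$ in $\QQ(Y)$ lies over $g(z)$ and has valuation ring $V_\mathfrak{P}\cap k(g(z))$. We say that $\mathfrak{P}$ {\bf has a center on} an open subscheme $U\subseteq X$ if $\Spec k(z)\to X$ extends to $\Spec V_\mathfrak{P}\to U$.
\end{PAR}

\begin{LEMMA}\label{LEMMAEU}
The points of $\QQ(X)$ having a center on $U$ form an open $e_U$ of $\QQ(X)$.
\end{LEMMA}
\begin{proof}
Taking a finite union, we may assume that $U$ is affine. Let $u_1,\dots,u_r$ generate the $k$-algebra $\OO(U_0)$. A point has a center on $U$ if and only if $z\in U$ and all $u_l(z)$ are in $V_\mathfrak{P}$.

By Lemma~\ref{LEMMAOPEN},~1.\@ we may work over an affine open subscheme $W\subseteq X$. Let $I\subseteq\OO(W_0)$ be the ideal of $W\setminus U$. As $X$ is separated, $W_0\cap U_0$ is affine and its ring is generated by $\OO(W_0)$ and $\OO(U_0)$. The ideal $I$ generates the unit ideal in this ring. So there is an equation
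\[ 1=\sum_i g_ih_i, \qquad g_i\in I,\ h_i\in\OO(U_0). \]
If $\mathfrak{P}$ lies over $W$ and has a center on $U$, then $h_i(z)\in V_\mathfrak{P}$ for all $i$. Hence some $g_i(z)$ is not in the maximal ideal of $V_\mathfrak{P}$, i.e.\@ $\mathfrak{P}$ lies in $[g_i]$. Therefore our set is the intersection of the open $\bigvee_i[g_i]$ of $\QQ(W)$, whose points lie over $W\cap U$, with the open $\bigwedge_l\bd{u_l}$ of $\QQ(W\cap U)$. Now apply Lemma~\ref{LEMMAOPEN},~2.
\end{proof}

\begin{PROP}\label{PROPCONSTR}
The categories $\DD_A(X):=\QQ(X)_{e_X}$ form a coherent six-functor-formalism with $\DD_A(\Spec k)=\CC$. For $j:\Af^1\to\PP^1$ we have $j_!\one=b$.
\end{PROP}
\begin{proof}
Let $f:X\to Y$ be a morphism and let $U,U'\subseteq Y$ be open. Comparing points we get
\[ e_X\le f^*e_Y, \qquad e_{f^{-1}U}=e_X\wedge f^*e_U, \qquad e_{U\cup U'}=e_U\vee e_{U'}, \qquad e_{U\cap U'}=e_U\wedge e_{U'}. \]
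The second and fourth relation use that centers on $Y$ are unique. If $f$ is proper then $e_X=f^*e_Y$ by the valuative criterion. Also $e_{\Spec k}=\one$ and $e_\emptyset=0$.

By the first relation the functor $\QQ$ passes to the quotients $\DD_A(X)$. The points of $e_U$ lie over $U$, hence
\[ \DD_A(U)=\QQ(Y)_{e_U}=\DD_A(Y)_{e_U}. \]
Together with the second relation this gives (C1). The last two relations and (\ref{eqglue}) give (C3).

Let $f$ be proper and let $X'\to Y'$ be any base change of $f$. Since $e_{X'}$ is the pull-back of $e_{Y'}$, we have
\[ \DD_A(X')=\QCoh(X)\otimes_{\QCoh(Y)}\DD_A(Y'). \]
So the adjunction between pull-back and push-forward along $X'\to Y'$ is obtained from the $\QCoh(Y)$-linear adjunction $f^*\dashv f_*$ by tensoring with $\DD_A(Y')$. This gives (C2). Finally $e_{\Af^1}$ and $b$ have the same points.
\end{proof}

\section{The classification}\label{SECCLASS}

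\begin{LEMMA}\label{LEMMAGAGA}
Let $\DD$ be a coherent six-functor-formalism and let $f:X\to Y$ be proper. Then
\[ F:\QCoh(X)\otimes_{\QCoh(Y)}\DD(Y)\to\DD(X) \]
is an equivalence.
\end{LEMMA}
\begin{proof}
The source is generated under colimits by the objects $\EE\otimes M$ with $\EE$ perfect. The exchange morphism $f_*\otimes\id\to f_*\circ F$ is invertible on these by (C2). Both functors preserve colimits, so it is invertible. Since
\[ \Hom(\EE\otimes M,N)=\Hom(M,(f_*\otimes\id)(\EE^\vee\otimes N)), \]
and likewise in $\DD(X)$, the functor $F$ is fully faithful.

Let $\Delta:X\to X\times_YX$ be the diagonal, which is proper. For $M\in\DD(X)$ we have by (C2)
\[ M=\pr_{2,*}(\iota(\Delta_*\OO_X)\otimes\pr_1^*M). \]
The object $\Delta_*\OO_X$ lies in the category generated under colimits by the $\pr_1^*\EE\otimes\pr_2^*\FF$. Hence $M$ lies in the category generated under colimits by the objects
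\[ \pr_{2,*}(\pr_1^*(\EE\otimes M)\otimes\pr_2^*\FF)=f^*f_*(\EE\otimes M)\otimes\FF. \]
These are in the image of $F$.
\end{proof}

The next lemma is stated with weak hypotheses because it will be used again in Section~\ref{SECINITIAL}.

\begin{LEMMA}\label{LEMMARECOG}
Let $\HH$ be a functor from smooth quasi-projective $k$-schemes to tensor categories, under $\QCoh$, which satisfies (C1) and (C3). Form $\QQ$ with $\CC=\HH(\Spec k)$. Assume that for all $X=(\PP^1)^n$ the canonical functor $\QQ(X)\to\HH(X)$ is fully faithful, and that its image contains $\epsilon_U:=j_!\one$ for every open subscheme $j:U\to X$. Then there is a unique germ algebra $A$ in $\CC$ with $b=\epsilon_{\Af^1}$.
\end{LEMMA}
\begin{proof}
We regard $\epsilon_U$ as an open of $\QQ(X)$. An object $M$ of $\QQ(X)$, or of $\QQ(U)$, vanishes in $\HH(U)$ if and only if $\epsilon_U\otimes M=0$. Applying this to $\fib(\one\to\OO_U)$ shows that $\epsilon_U$ is an $\OO_U$-module.

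Put $b:=\epsilon_{\Af^1}$ and let $b'$ be the open belonging to the chart $\Spec k[t]$. By (C3) we have $b\vee b'=\one$. Hence $\one/b=\one/b\otimes b'$ is the push-forward of an idempotent algebra $A$ on this chart. By base change the restriction of $b$ to $t=0$ vanishes, which is (G1).

We check the relations of Lemma~\ref{LEMMAG2},~2. The open $b'$ is the pull-back of $b$ under $x\mapsto1/x$, so $b\vee b'=\one$ gives the relation on $\mathbb{G}_m$. The object $\one/b$ vanishes in $\HH(\Af^1)$. By naturality, for every function $f$ on $U$ the object $\one/\bd{f}$ vanishes in $\HH(U)$, i.e.\@ $\epsilon_U\le\bd{f}$. Take $U=\Spec k$ and $U=\Af^2$. As $\epsilon_{\Af^2}=\bd{x_1}\wedge\bd{x_2}$ by (C1), we get the other two relations.
\end{proof}

By Lemma~\ref{LEMMAGAGA} the hypotheses hold for every coherent six-functor-formalism $\DD$. We call $A$ the germ algebra of $\DD$.

\begin{HAUPTSATZ}\label{MAINCLASS}
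The functor $\DD\mapsto(\DD(\Spec k),A)$ is an equivalence from the category of coherent six-functor-formalisms to the category of pairs $(\CC,A)$ consisting of a tensor category and a germ algebra in it. Its inverse is $(\CC,A)\mapsto\DD_A$.
\end{HAUPTSATZ}
\begin{proof}
The functor is essentially surjective by Proposition~\ref{PROPCONSTR}.

Let $\DD$ be given, with associated pair $(\CC,A)$. We first show that $\QQ\to\DD$ induces an equivalence $\DD_A\cong\DD$. Let $U\subseteq X$ be open and choose a compactification $X\subseteq\overline{X}$ over $k$. By Lemma~\ref{LEMMAGAGA} we have $\DD(\overline{X})=\QQ(\overline{X})$, so $\DD(U)=\QQ(\overline{X})_{\epsilon_U}$ for an open $\epsilon_U$. As before, $\epsilon_U$ is an $\OO_U$-module. Hence we may regard it as an open of $\QQ(X)$ or of $\QQ(U)$, and
\[ \DD(U)=\QQ(X)_{\epsilon_U}=\QQ(U)_{\epsilon_U}. \]
In particular $\epsilon_U$ does not depend on the choices. We have to show $\epsilon_X=e_X$. For $X=\Af^n\subseteq(\PP^1)^n$ both are equal to $\bigwedge_i\bd{x_i}$. An affine $X$ admits a closed immersion into some $\Af^n$. Both opens are then pulled back from $\Af^n$, by Lemma~\ref{LEMMAGAGA} and by the valuative criterion, respectively. In general, both are the union of the opens attached to an affine cover, by (C3).

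Now let $\DD'$ be a second formalism, with pair $(\CC',A')$. Natural transformations $\QQ\to\DD'$ under $\QCoh$ are the same as tensor functors $G:\CC\to\CC'$. Since $\QQ\to\DD$ is point-wise a localization, the morphisms $\DD\to\DD'$ form a union of components of the space of these $G$. If $G$ comes from a morphism then it commutes with $j_!$ for $\Af^1\subseteq\PP^1$, so $G(A)\cong A'$. Conversely, if $G(A)\cong A'$ then $G$ preserves the valuations of \ref{PARVAL}, and hence the opens $e_U$. It therefore induces a transformation $\DD\to\DD'$ commuting with all $j_!$. This commutes with proper push-forward by Lemma~\ref{LEMMAGAGA}.
\end{proof}

\begin{KOR}\label{KORAUTO}
Let $\DD$ be a coherent six-functor-formalism.
\begin{enumerate}
\item We have $\DD(X\times_YZ)=\DD(X)\otimes_{\DD(Y)}\DD(Z)$ for all fiber products in $\mathcal{S}$.
\item If $f$ is smooth and quasi-projective of relative dimension $d$, then $f_\sharp:=f_!(\omega_f[d]\otimes-)$ is left adjoint to $f^*$ and satisfies base change and the projection formula.
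\item On ordinary schemes, $\DD$ is a sheaf for the \'etale topology.
\end{enumerate}
\end{KOR}
\begin{proof}
1.\@ If $X\to Y$ is proper this follows from Lemma~\ref{LEMMAGAGA}, and if it is an open immersion from \ref{PAROPEN}. The general case follows by composition.

2.\@ Factor $f$ into a regular closed immersion $i$ of codimension $c$, an open immersion, and the projection $\pi$ of a projective $n$-space. On quasi-coherent sheaves $i^*$ and $\pi^*$ have the left adjoints $i_*(\det N_i[-c]\otimes-)$ and $\pi_*(\omega_\pi[n]\otimes-)$, which are linear over the base. By Lemma~\ref{LEMMAGAGA} the same holds in $\DD$. Composing, we get a left adjoint of $f^*$ which is linear over the base and is given by the stated formula. Base change follows from 1.

3.\@ For a finite locally free surjection $g:X'\to X$, the category $\DD(X')$ is that of $g_*\OO$-modules in $\DD(X)$ by Lemma~\ref{LEMMAGAGA}. Since $\OO\to g_*\OO$ splits Zariski locally, $g$ is of universal descent. Covers of universal descent form a topology \cite[Lemma~3.1.2]{LZ12}. An \'etale cover of an affine scheme is refined by a finite locally free surjection followed by a Zariski cover \cite[Tag~02LH]{Stacks}.
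\end{proof}

\section{Kernels and the solid formalism}\label{SECSOLID}

In this section $\DD$ is a coherent six-functor-formalism with pair $(\CC,A)$, and $p:\Af^n\to\Spec k$ is the projection. We write $x=(x_1,\dots,x_n)$ and $t=(t_1,\dots,t_m)$, use multi-indices, and abbreviate $\ev^{\otimes n}$ to $\ev$.

\begin{LEMMA}\label{LEMMAPN}
There is an isomorphism $p_\sharp\one\cong A^{\otimes n}$ under which the counit $p_\sharp\one\to\one$ becomes $\ev$ and $x_i$ acts as $S_i$. Hence
\[ \Hom(A^{\otimes n},M)=\Hom_{\DD(\Af^n)}(\one,p^*M), \]
and for $M=\one$ the functor $\iota$ induces the morphism
\begin{equation}\label{eqpoly}
k[x]\to\Hom(A^{\otimes n},\one), \qquad x^\alpha\mapsto\ev\circ S^\alpha.
\end{equation}
\end{LEMMA}
\begin{proof}
By base change and the projection formula it suffices to treat $n=1$. We have
\[ p_\sharp\one=R\Gamma(\PP^1,b\otimes\omega)[1]=(A[1/t]/k[x])\,dx, \]
which is identified with $A$ by Lemma~\ref{LEMMAG2},~1. The counit is the second morphism in the cofiber sequence
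\[ A\,dt\to(A[1/t]/k[x])\,dx\to R\Gamma(\PP^1,\omega)[1]=\one. \]
Since $dt=-t^2dx$, the first morphism is identified with $-t:A\to A$. So the counit is $\ev$ up to an automorphism of $\one$, by which we rescale the identification.
\end{proof}

\begin{DEF}\label{DEFALG}
The formalism $\DD$ is called {\bf algebraic} if:
\begin{itemize}
\item[(A1)] For all $X$ the unit of $\DD(X)$ is compact and $\iota:\QCoh(X)\to\DD(X)$ is fully faithful.
\item[(A2)] $\CC$ is generated under colimits by the $f_!\EE$ for $f:X\to\Spec k$ and $\EE\in\QCoh(X)$.
\end{itemize}
\end{DEF}

\begin{LEMMA}\label{LEMMAALG}
Condition (A1) holds if and only if, for all $n\ge0$, the object $A^{\otimes n}$ is compact and (\ref{eqpoly}) is invertible. Condition (A2) holds if and only if the shifts of the $A^{\otimes n}$ generate $\CC$.
\end{LEMMA}
\begin{proof}
The ``only if'' part of the first assertion follows from Lemma~\ref{LEMMAPN}. For the converse, embed $\DD(\Af^n)$ into the $k[x]$-modules in $\CC$ as in \ref{PAROPEN}. The Koszul complex resolves an object $M$ functorially by finite sums of copies of $p^*M_0$, where $M_0\in\CC$ is the underlying object. As $M\mapsto M_0$ preserves colimits, Lemma~\ref{LEMMAPN} shows that the unit of $\DD(\Af^n)$ is compact. By (\ref{eqpoly}) we then have $\Hom(\one,\iota\EE)=R\Gamma(\EE)$ for all $\EE\in\QCoh(\Af^n)$. Both statements pass to affine $X$ by push-forward along a closed immersion into $\Af^n$, and to all $X$ by (C3). Full faithfulness follows because $\QCoh(X)$ is generated by dualizable objects.

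By (C3), any $f_!\EE$ is a finite colimit of objects of the same form with $X$ affine. By (C2) we can then assume $X=\Af^n$. In this case $f_!\EE$ is generated under colimits by the shifts of $p_!\one\cong A^{\otimes n}[-n]$. This gives the second assertion.
\end{proof}

\begin{PAR}\label{PARKERNEL}
Assume that (\ref{eqpoly}) is invertible for all $n$. The {\bf kernel} of a morphism $\varphi:A^{\otimes n}\to A^{\otimes m}$ is
\[ K_\varphi:=\sum_\beta(\ev\circ S^\beta\circ\varphi)\,t^\beta\ \in\ k[x][[t]]. \]
Let $x_i$ act on $\varphi$ by $S_i$ on the source and let $t_i$ act on the target. Then $\varphi\mapsto K_\varphi$ is $k[x,t]$-linear, and it maps $\mathrm{unit}\circ\ev$ to $1$. Morphisms of pairs preserve $\ev$ and $S$, hence they preserve kernels.

Let $\KK$ be the ordinary symmetric monoidal category of the modules $k[[t_1,\dots,t_n]]$, $n\ge0$, with continuous $k$-linear maps and the completed tensor product. Its morphisms correspond bijectively to their kernels $\sum_\alpha x^\alpha\varphi(t^\alpha)\in k[x][[t]]$. We call a kernel {\bf rational} if it lies in the localization of $k[x,t]$ at $1+(t)$.
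\end{PAR}

\begin{DEF}
A {\bf calculus} is a $k$-linear symmetric monoidal subcategory $\RR\subseteq\KK$ containing all morphisms with rational kernel. We denote by $\CC_\RR$ its derived category, i.e.\@ the tensor category of additive presheaves of spectra on the additive hull of $\RR$.
\end{DEF}

The objects of $\RR$ are compact generators of $\CC_\RR$. The mapping complexes between them are the modules of morphisms in $\RR$, placed in degree zero.

\begin{PROP}\label{PROPCALC}
\begin{enumerate}
\item For every calculus $\RR$, the algebra $A=k[[t]]$ is a germ algebra in $\CC_\RR$. The associated formalism $\DD_\RR$ is algebraic.
\item For every algebraic $\DD$, the kernels $K_\varphi$ form a calculus.
\end{enumerate}
\end{PROP}
\begin{proof}
1.\@ The unit and $\ev$ have kernel $1$. The operators $t$, $S$, and the multiplication $\mu$ have the kernels
\[ \frac{t}{1-xt}, \qquad \frac{x}{1-xt}, \qquad \frac{1}{(1-x_1t)(1-x_2t)}. \]
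So $A$ is a commutative $k[t]$-algebra in $\CC_\RR$ satisfying (G1). It is idempotent because the sequence
\[ 0\to A^{\otimes2}\xrightarrow{\ t_2-t_1\ }A^{\otimes2}\xrightarrow{\ \mu\ }A\to0 \]
is split exact in $\RR$. A splitting is given by $\id\otimes\mathrm{unit}$ and by the operator
\[ F\mapsto\frac{F(t_1,t_2)-F(t_1,t_1)}{t_2-t_1}, \quad\text{with kernel}\quad \frac{x_2}{(1-x_1t_1)(1-x_2t_1)(1-x_2t_2)}. \]
The operators in (G2) are invertible in $\KK$ by the geometric series. Their inverses have the kernels $g^{-1}\prod_i(1-x_it_i)^{-1}$, where $g$ is $1-ct$, $1-t_1t_2$, $1-(x_1+x_2)t_3$, and $1-x_1x_2t_3$, respectively. These are rational. Finally, $\DD_\RR$ is algebraic by Lemma~\ref{LEMMAALG}.

2.\@ The kernel $K_\varphi$ is the matrix of $\Hom(\varphi,\one)$ in the bases (\ref{eqpoly}). Hence the kernels form a $k$-linear symmetric monoidal subcategory of $\KK$. To see that it contains the rational kernels, it suffices by \ref{PARKERNEL} to show that every $g\in1+(t)$ acts invertibly on
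\[ \Hom(A^{\otimes n},A^{\otimes m})=\Hom_{\QQ(\Af^n)}(e_{\Af^n},\,e_{\Af^n}\otimes A^{\otimes m}). \]
As a $k[x,t]$-module the second argument is the object $\bigotimes_i\bd{x_i}\otimes\bigotimes_l\one/[t_l]$ of $\QQ(\Af^{n+m})$. For a point lying in it, the $x_i(z)$ are in $V_\mathfrak{P}$ and the $t_l(z)$ are in the maximal ideal of $V_\mathfrak{P}$. So $g(z)\ne0$. By \ref{PARPOINTS} the object is a module over $\OO[1/g]$.
\end{proof}

\begin{PAR}
We call $\DD_\blacksquare:=\DD_\KK$ the {\bf solid formalism}. If $k$ is finitely generated over $\Z$, it is the light version of the formalism of Clausen and Scholze. Indeed, the derived category of light solid $k$-modules is generated by the compact projective object $\prod_{\mathbb{N}}k$, with the same morphisms and tensor products as in $\KK$. Solid modules over an algebra with generators $x_i$ are then obtained by annihilating the idempotent algebras $k((1/x_i))$, as in Section~\ref{SECGERM}. See \cite[Lecture~VIII]{Sch19} and \cite{RC26}. For other $k$ we take $\DD_\KK$ as the definition.
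\end{PAR}

\begin{HAUPTSATZ}\label{MAINFINAL}
Let $\DD$ be an algebraic coherent six-functor-formalism. The space of morphisms $\Phi:\DD\to\DD_\blacksquare$ is contractible. The morphism $\Phi$ is an equivalence if and only if, for all $n$, the object $p_!\one=R\Gamma_c(\Af^n,\OO)$ is reflexive w.r.t.\@ $\mathcal{HOM}(-,\one)$.
\end{HAUPTSATZ}
\begin{proof}
By Main theorem~\ref{MAINCLASS} we may work with pairs. Let $\CC^\omega$ be the category of compact objects, which is the thick subcategory generated by the $A^{\otimes n}$. Consider the lax symmetric monoidal functor
\[ H:=\Hom(-,\one):(\CC^\omega)^{\op}\to\Mod_k. \]
By (\ref{eqpoly}) it is symmetric monoidal, and it has values in the thick subcategory $\mathcal{T}$ generated by the free module of countable rank. For $\CC=\CC_\KK$ it is an equivalence onto $\mathcal{T}$. In general, $H$ therefore defines a tensor functor $\Phi:\CC\to\CC_\KK$, which maps $\varphi$ to the operator with kernel $K_\varphi$. The object $\Phi(A)$ is $k[[t]]$. The unit and $t$ act on it in the usual way, by the defining relations of $\ev$ and $S$. An idempotent algebra is determined by its unit, so $\Phi$ is a morphism of pairs.

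Let $G$ be any morphism of pairs $\CC\to\CC_\KK$. It preserves compact objects. Hence it is the same as the $k$-linear symmetric monoidal functor
\[ H_G:=\Hom(G(-),\one):(\CC^\omega)^{\op}\to\mathcal{T}\subseteq\Mod_k. \]
The functor $H$ is the unit for the Day convolution. So it is the initial object among the $k$-linear exact lax symmetric monoidal functors $(\CC^\omega)^{\op}\to\Mod_k$. The unique morphism $H\to H_G$ is given by applying $G$. On $A^{\otimes n}$ it is the identity of $k[x]$, because $G$ preserves $\ev$ and $S$. Hence it is invertible. The morphisms of pairs thus form a non-empty full subcategory of the category of initial objects, which is contractible.

Since $A^{\otimes n}$ is compact, (\ref{eqpoly}) for $n+m$ shows that the morphism
\[ (\ev\circ S^\beta)_\beta:\ \bigoplus_\beta\one\to\mathcal{HOM}(A^{\otimes m},\one) \]
becomes invertible after applying $\Hom(A^{\otimes n},-)$. Hence it is invertible, and the bidual of $A^{\otimes m}$ is $\prod_\beta\one$. Applying $\Hom(A^{\otimes n},-)$ to the biduality morphism gives
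\[ \Hom(A^{\otimes n},A^{\otimes m})\to k[x][[t]], \qquad \varphi\mapsto K_\varphi. \]
So all $A^{\otimes m}$ are reflexive if and only if $\Phi$ is fully faithful on the compact generators, that is, if and only if $\Phi$ is an equivalence. By Lemma~\ref{LEMMAPN} these objects are the $R\Gamma_c(\Af^m,\OO)$ up to shift.
\end{proof}

\begin{BEM}
If $\DD$ satisfies only (A1), the theorem applies to the subcategory of $\CC$ generated by the $A^{\otimes n}$. In particular, (A1) and reflexivity imply that $\DD(\Spec k)$ contains the light solid $k$-modules as a full subcategory.
\end{BEM}

\begin{BEISPIEL}
Let $k\subseteq\mathbb{C}$, for instance $k=\Z$, and let $s\ge1$ be real. Let $\RR_s$ consist of the kernels $\sum c_{\alpha\beta}x^\alpha t^\beta$ for which there is a constant $C$ with
\[ c_{\alpha\beta}=0 \ \text{ if } |\alpha|>C(|\beta|+1), \qquad |c_{\alpha\beta}|\le\exp(C(|\beta|+1)^s). \]
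Rational kernels satisfy this with $s=1$. The conditions are stable under sums and tensor products. They are stable under composition, because in $\sum_\beta c_{\alpha\beta}c'_{\beta\gamma}$ only indices with $|\beta|\le C'(|\gamma|+1)$ occur. So $\RR_s$ is a calculus. The series $\sum_n\lfloor\exp(n^s)\rfloor t^n$ lies in $\RR_{s'}$ exactly for $s'\ge s$. As morphisms preserve kernels, the $\DD_{\RR_s}$ are pairwise inequivalent.
\end{BEISPIEL}

\section{The initial formalism}\label{SECINITIAL}

\begin{PROP}\label{PROPINITIAL}
There is an initial pair $(\UU,A)$. The $A^{\otimes n}$ are compact generators of $\UU$.
\end{PROP}
\begin{proof}
The small, idempotent complete, stable, $k$-linear symmetric monoidal categories form a presentable category. In such a category a germ algebra makes sense. It is a commutative algebra $A$ with a morphism of commutative $k$-algebras $k[t]\to\Hom(\one,A)$, such that $A^{\otimes2}/(t_2-t_1)\to A$ and the morphisms in (G1) and (G2) are invertible. The space of these data is an accessible functor of the category and preserves limits. Hence it is corepresented by a category $\UU_0$. The thick subcategory generated by the $A^{\otimes n}$ is symmetric monoidal and contains the germ algebra, so it is all of $\UU_0$.

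Put $\UU:=\mathrm{Ind}(\UU_0)$. Every tensor category is the union of its subcategories of $\kappa$-compact objects, which for large $\kappa$ are of the above kind. Hence $(\UU,A)$ is initial.
\end{proof}

This gives no information on morphisms. To compute them we exhibit $\UU$ as a retract of a category of sheaves. The construction follows the pattern of \cite{DG22}, with homotopy invariance replaced by Serre's computation of the cohomology of $\PP^1$. A projective bundle formula is imposed in a similar way in \cite{AI22}.

\begin{PAR}\label{PARH}
Let $X$ be a smooth quasi-projective $k$-scheme and let $\Sm_X$ be the category of smooth quasi-projective $X$-schemes. Let $\Sh(X)$ be the category of \'etale sheaves of spectra on $\Sm_X$ and let $\Sh(X,\OO)$ be the category of $\OO$-modules in it. As $X$ is smooth, $\OO$ is pulled back from $\Spec k$. Hence
\begin{equation}\label{eqshO}
\Sh(X,\OO)=\Sh(X)\otimes_{\Sh(\Spec k)}\Sh(\Spec k,\OO).
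\end{equation}
These categories form a functor under $\QCoh$. For smooth $f$ there is a left adjoint $f_\sharp$ of $f^*$ satisfying base change and the projection formula.

We call $M\in\Sh(X,\OO)$ {\bf local} if for all $f:T\to X$ in $\Sm_X$
\[ M(T)\xrightarrow{\ \sim\ }R\Gamma(\PP^1_T,M) \qquad\text{and}\qquad R\Gamma(\PP^1_T,M\otimes\OO(-1))=0. \]
With $\pi:\PP^1_T\to T$, this means that $M$ is right orthogonal to the objects
\begin{equation}\label{eqrel}
f_\sharp\fib(\pi_\sharp\OO\to\OO) \qquad\text{and}\qquad f_\sharp\pi_\sharp\OO(1).
\end{equation}
The family (\ref{eqrel}) is stable under pull-backs, under the functors $g_\sharp$, and under tensoring with the generators $g_\sharp\OO$. Hence the quotients $\HH(X)$ of $\Sh(X,\OO)$ by these objects are tensor categories, and $g^*$ and $g_\sharp$ pass to them. The functor $\HH$ satisfies (C1), with $j_!=j_\sharp$. It satisfies (C3) by (\ref{eqglue}). We identify $\HH(X)$ with the category of local objects.
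\end{PAR}

\begin{LEMMA}\label{LEMMAH}
The functor $\HH$ satisfies the hypotheses of Lemma~\ref{LEMMARECOG}. Hence $\HH(\Spec k)$ contains a germ algebra $A_\HH$.
\end{LEMMA}
\begin{proof}
On quasi-coherent sheaves $\pi^*$ has the left adjoint $\pi_\sharp=\pi_*(\omega[1]\otimes-)$. In $\HH(T)$ the exchange morphism $\pi_\sharp\iota\EE\to\iota\pi_\sharp\EE$ is invertible for $\EE=\OO$ and $\EE=\OO(1)$, by construction. These generate $\QCoh(\PP^1_T)$ as a $\QCoh(T)$-module, so it is always invertible. By induction the same holds for the projections $X\times T\to T$, where $X=(\PP^1)^n$.

Let $q:X\to\Spec k$ be the projection. By the above and the projection formula, $\QQ(X)\to\HH(X)$ commutes with $q_\sharp$. Hence it preserves
\[ \Hom(N,\FF\otimes q^*M)=\Hom(q_\sharp(N\otimes\FF^\vee),M) \]
for $N\in\QQ(X)$, $M\in\HH(\Spec k)$, and $\FF$ perfect. By Beilinson's resolution, the structure sheaf $\OO_\Delta$ of the diagonal lies in the thick subcategory generated by external products of perfect complexes. So every object of $\QQ(X)$ lies in the thick subcategory generated by the $\FF\otimes q^*M$. Therefore $\QQ(X)\to\HH(X)$ is fully faithful, and its image is thick.

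Let $j:U\to X$ be open and put $\epsilon=j_\sharp\one$. The scheme $U\times X$ is covered by $U\times U$ and by the complement of the diagonal, on which $\OO_\Delta$ vanishes. The same holds for $X\times U$. By (C3) we get in $\HH(X\times X)$
\[ \OO_\Delta\otimes\pr_1^*\epsilon\ \cong\ \OO_\Delta\otimes\pr_1^*\epsilon\otimes\pr_2^*\epsilon\ \cong\ \OO_\Delta\otimes\pr_2^*\epsilon. \]
Apply $\pr_{2,\sharp}(\pr_1^*\omega_X^{-1}[-n]\otimes-)$. By the first paragraph the right hand side becomes $\epsilon$. The left hand side becomes an object of the thick subcategory generated by the $q^*q_\sharp(\EE\otimes\epsilon)\otimes\FF$ with $\EE,\FF$ perfect. So $\epsilon$ lies in the image of $\QQ(X)$.
\end{proof}

\begin{LEMMA}\label{LEMMAPSI}
For every pair $(\CC,A)$ there exists a morphism $\Psi:(\HH(\Spec k),A_\HH)\to(\CC,A)$.
\end{LEMMA}
\begin{proof}
Let $\DD=\DD_A$. By Corollary~\ref{KORAUTO},~2.\@, its restriction to ordinary quasi-projective schemes is a cocomplete pullback formalism in the sense of \cite{DG22}. The initial such formalism is given by presheaves on $\Sm_X$ \cite[\S\S3--4]{DG22}. Thus $(f:T\to X)\mapsto f_\sharp\one$ defines symmetric monoidal functors from presheaves on $\Sm_X$ to $\DD(X)$, which preserve colimits, are natural in $X$, and commute with the $g_\sharp$. By stability and Corollary~\ref{KORAUTO},~3.\@ they induce functors $\Sh(X)\to\DD(X)$.

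For $X=\Spec k$ the right adjoint maps $\one$ to the sheaf of rings $T\mapsto\End_{\DD(T)}(\one)$. This receives a morphism from $\OO$ by $\iota$. By (\ref{eqshO}) we obtain an extension $\Sh(X,\OO)\to\DD(X)$. It is compatible with $\iota$. Indeed, by descent it suffices to see this on affine $X$, where a tensor functor out of $\QCoh(X)$ is the same as a morphism of algebras $\OO(X)\to\End(\one)$.

In $\DD$ the functor $\pi_\sharp$ commutes with $\iota$, so the objects (\ref{eqrel}) are annihilated. We get a transformation $\HH\to\DD$ under $\QCoh$ which commutes with the $j_!$. It maps $A_\HH$ to $A$.
\end{proof}

We say that $k$ has {\bf positive characteristic} if $Nk=0$ for some integer $N>0$. Let $k[x,t]^h$ be the henselization of $k[x,t]$ along $(t)$. It is noetherian and $(t)$ lies in its Jacobson radical. Hence it is a subring of its completion $k[x][[t]]$.

\begin{LEMMA}\label{LEMMAHOM}
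For $A_\HH$ the morphism (\ref{eqpoly}) is invertible. If $k$ has positive characteristic, then $\Hom(A_\HH^{\otimes n},A_\HH^{\otimes m})$ is concentrated in degree zero, and $\varphi\mapsto K_\varphi$ identifies it with $k[x,t]^h$.
\end{LEMMA}
\begin{proof}
Consider $j:\Af^n\to(\PP^1)^n$. By Lemma~\ref{LEMMAPN}, and by the full faithfulness in Lemma~\ref{LEMMAH}, we have for every local $M$
\begin{equation}\label{eqeval}
\Hom(A_\HH^{\otimes n},M)=\Hom_{\HH((\PP^1)^n)}(j_\sharp\one,q^*M)=M(\Af^n).
\end{equation}
The sheaf $\OO$ is local, which gives the first assertion.

Now let $X=(\PP^1)^m$, let $i$ be the inclusion of the section $t_1=\dots=t_m=0$, and let $j:U\to X$ be its complement. The restriction of $j_\sharp\OO\in\Sh(X,\OO)$ to the small \'etale site of any $T\in\Sm_X$ is the classical extension by zero $j_{T,!}\OO$. It is a torsion sheaf. By the proper base change theorem \cite[XII, 5.1]{SGA4}, the direct image along $\pi:\PP^1_T\to T$ of torsion sheaves commutes with extension by zero. Since $R\pi_*\OO=\OO$ and $R\pi_*\OO(-1)=0$, it follows that {\em $j_\sharp\OO$ is local}. So the object $\one/j_\sharp\one$ of $\HH(X)$ is the sheaf $\OO/j_\sharp\OO$.

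On the other hand, $U$ is the union of the subschemes $\{t_l\ne0\}$. Hence $\one/j_\sharp\one$ is the external power of $A_\HH$, and its push-forward to $\Spec k$ is $A_\HH^{\otimes m}$. With (\ref{eqeval}) we get
\[ \Hom(A_\HH^{\otimes n},A_\HH^{\otimes m})=(\OO/j_\sharp\OO)(\Af^n\times X)=R\Gamma_{\text{\'et}}(\Af^n,\,i^{-1}\OO_{\Af^n\times X}). \]
By Gabber's theorem \cite{Gab94}, for a henselian pair $(B,I)$ a torsion sheaf has the same \'etale cohomology on $\Spec B$ and on $\Spec B/I$. So the last complex is
\[ R\Gamma_{\text{\'et}}(\Spec k[x,t]^h,\OO)=k[x,t]^h. \]
The kernel is a $k[x,t]$-linear map $k[x,t]^h\to k[x][[t]]$ with $1\mapsto1$. Reducing modulo the powers of $(t)$ shows that it is the inclusion.
\end{proof}

\begin{HAUPTSATZ}\label{MAININITIAL}
There is an initial coherent six-functor-formalism $\DD_{\mathrm{univ}}$. It is algebraic, and its kernels form the smallest calculus. If $k$ has positive characteristic, then the rings $k[x,t]^h$ form a calculus $\RR^h$, and $\DD_{\mathrm{univ}}\to\DD_{\RR^h}$ is an equivalence.
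\end{HAUPTSATZ}
\begin{proof}
By Main theorem~\ref{MAINCLASS}, the formalism associated with the pair $(\UU,A)$ of Proposition~\ref{PROPINITIAL} is initial. By Lemmas~\ref{LEMMAH} and~\ref{LEMMAPSI} there are morphisms of pairs
\[ \UU\longrightarrow\HH(\Spec k)\xrightarrow{\ \Psi\ }\UU. \]
Their composition is the identity because $\UU$ is initial. So the morphism (\ref{eqpoly}) for $\UU$ is a retract of the one for $\HH(\Spec k)$, which is invertible by Lemma~\ref{LEMMAHOM}. Hence $\DD_{\mathrm{univ}}$ is algebraic by Lemma~\ref{LEMMAALG}. Its kernels form a calculus by Proposition~\ref{PROPCALC},~2. This is contained in any calculus $\RR$, because there is a morphism $\DD_{\mathrm{univ}}\to\DD_\RR$ and it preserves kernels.

Let $k$ have positive characteristic. By Lemma~\ref{LEMMAHOM}, the functor $\Psi$ induces a split epimorphism
\[ k[x,t]^h\to\Hom_\UU(A^{\otimes n},A^{\otimes m}). \]
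In particular the target is concentrated in degree zero. The map preserves kernels, so it is also injective. Hence the calculus of $\DD_{\mathrm{univ}}$ is $\RR^h$, and $\UU\to\CC_{\RR^h}$ is fully faithful on the compact generators. It maps them to compact generators, so it is an equivalence.
\end{proof}

\begin{BEISPIEL}
The operator which takes the diagonal $\sum_i c_{(i,\dots,i)}t^i$ of a power series $\sum_\alpha c_\alpha t^\alpha$ in $n$ variables has the rational kernel $1/(1-x_1\cdots x_nt)$. So every calculus is stable under taking diagonals. Over a field, $k[t_1,\dots,t_n]^h$ is the ring of algebraic power series. In positive characteristic we thus recover the theorem of Furstenberg and Deligne that diagonals of algebraic power series are algebraic.

Over a field of characteristic zero every calculus contains the transcendental series $\sum_n\binom{2n}{n}^2t^n$, which is the diagonal of $(1-t_1-t_2)^{-1}(1-t_3-t_4)^{-1}$. Hence the hypothesis on the characteristic is necessary. In characteristic zero, no algebraic formalism can do without transcendental germs.
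\end{BEISPIEL}

\begin{BEM}\label{BEMOPEN}
For $k=\Z$ or $k=\mathbb{Q}$ we do not know whether $\DD_{\mathrm{univ}}$ is the formalism of the smallest calculus, i.e.\@ whether the complexes $\Hom_\UU(A^{\otimes n},A^{\otimes m})$ are concentrated in degree zero and embed into $k[x][[t]]$. This would mean in particular that every identity between diagonals of rational functions is a formal consequence of Definition~\ref{DEFGERM}, a statement in the spirit of the period conjecture of Kontsevich and Zagier.
\end{BEM}

\begin{thebibliography}{99}

\bibitem{AI22}
T.~Annala and R.~Iwasa.
\newblock Motivic spectra and universality of $K$-theory.
\newblock arXiv:2204.03434.

\bibitem{SGA4}
M.~Artin, A.~Grothendieck, and J.-L.~Verdier.
\newblock \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA~4), Tome~3}.
\newblock Lecture Notes in Mathematics 305. Springer, 1973.

\bibitem{Bal05}
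P.~Balmer.
\newblock The spectrum of prime ideals in tensor triangulated categories.
\newblock \emph{J. Reine Angew. Math.}, 588:149--168, 2005.

\bibitem{BF11}
P.~Balmer and G.~Favi.
\newblock Generalized tensor idempotents and the telescope conjecture.
\newblock \emph{Proc. Lond. Math. Soc.}, 102:1161--1185, 2011.

\bibitem{BFN10}
D.~Ben-Zvi, J.~Francis, and D.~Nadler.
\newblock Integral transforms and Drinfeld centers in derived algebraic geometry.
\newblock \emph{J. Amer. Math. Soc.}, 23:909--966, 2010.

\bibitem{BV26}
U.~Bunke and M.~Volpe.
\newblock A characterization of sheaves among six functor formalisms on LCH.
\newblock arXiv:2606.10453.

\bibitem{CS26}
D.~Clausen and P.~Scholze.
\newblock Condensed mathematics and complex geometry.
\newblock arXiv:2605.11731.

\bibitem{CLL25}
B.~Cnossen, T.~Lenz, and S.~Linskens.
\newblock Universality of span 2-categories and the construction of 6-functor formalisms.
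\newblock arXiv:2505.19192.

\bibitem{Del66}
P.~Deligne.
\newblock Cohomologie \`a support propre et construction du foncteur $f^!$.
\newblock Appendix to R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Mathematics 20. Springer, 1966.

\bibitem{Del84}
P.~Deligne.
\newblock Int\'egration sur un cycle \'evanescent.
\newblock \emph{Invent. Math.}, 76:129--143, 1984.

\bibitem{Dev23}
S.~Devadas.
\newblock GAGA for Henselian schemes.
\newblock arXiv:2306.01722.

\bibitem{DG22}
B.~Drew and M.~Gallauer.
\newblock The universal six-functor formalism.
\newblock \emph{Ann. K-Theory}, 7:599--649, 2022.

\bibitem{Fur67}
H.~Furstenberg.
\newblock Algebraic functions over finite fields.
\newblock \emph{J. Algebra}, 7:271--277, 1967.

\bibitem{Gab94}
O.~Gabber.
\newblock Affine analog of the proper base change theorem.
\newblock \emph{Israel J. Math.}, 87:325--335, 1994.

\bibitem{Hor16}
F.~H\"ormann.
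\newblock Six functor formalisms and fibered multiderivators.
\newblock arXiv:1603.02146.

\bibitem{LZ12}
Y.~Liu and W.~Zheng.
\newblock Enhanced six operations and base change theorem for higher Artin stacks.
\newblock arXiv:1211.5948.

\bibitem{Man22}
L.~Mann.
\newblock A $p$-adic 6-functor formalism in rigid-analytic geometry.
\newblock arXiv:2206.02022.

\bibitem{Ren25}
F.~Ren.
\newblock Coherent six-functor formalisms: Pro vs Solid.
\newblock arXiv:2506.21082.

\bibitem{RC26}
J.~E.~Rodr\'iguez Camargo.
\newblock Notes on solid geometry.
\newblock arXiv:2603.03012.

\bibitem{Sch19}
P.~Scholze.
\newblock Lectures on condensed mathematics (joint work with D.~Clausen).
\newblock arXiv:2605.03658.

\bibitem{Sch25}
P.~Scholze.
\newblock Six-functor formalisms.
\newblock arXiv:2510.26269.

\bibitem{Stacks}
The Stacks Project Authors.
\newblock \emph{The Stacks Project}.
\newblock \url{https://stacks.math.columbia.edu}.

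\bibitem{Zhu25}
Q.~Zhu.
\newblock Continuous six-functor formalism on locally compact Hausdorff spaces.
\newblock Preprint, 2025.

\end{thebibliography}

\end{document}
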